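\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Super Toeplitz Operators without Curvature Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the eigenvalues of super Toeplitz operators on the harmonic $(0,q)$-forms with values in a high power $L^k$ of a hermitian line bundle over a projective manifold. Nothing is assumed about the curvature. To leading order, the Bergman function attains the local Morse bound on a set $\Omega_k$ and vanishes elsewhere, and the eigenvalues are distributed like the symbol on $\Omega_k$. These sets have locally bounded perimeter and their curvature volume is independent of $k$. The last point rests on a proof that $k^{-n}\dim H^q(X,L^k)$ converges for every $q$, which was an open problem. For $0<q<n$ the sets themselves are only shown to converge along subsequences.
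\end{abstract}

\maketitle

\section{Introduction}

Fix a connected projective manifold $X$ of dimension $n\geq1$, an arbitrary hermitian metric $\omega$ on $X$, and a holomorphic line bundle $L$ with a smooth fiber metric, locally $e^{-\phi}$. Let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of $\frac i2\partial\db\phi$ with respect to $\omega$, and let $X(q)$ be the open set where $q$ of them are negative and $n-q$ are positive. For a given degree $q$ we put
\[
\omega_n=\omega^n/n!,\qquad m=\pi^{-n}|\lambda_1\cdots\lambda_n|\,1_{X(q)},\qquad \mu=m\,\omega_n .
\]
Demailly's Morse inequalities \cite{de} give $\dim H^q(X,L^k)\leq k^n\mu(X)+o(k^n)$.

For positive $L$, the distribution of the eigenvalues of a Toeplitz operator on $H^0(X,L^k)$ was found by Boutet de Monvel and Guillemin \cite{bg}. Berman \cite{super} introduced super Toeplitz operators $T_f$ on the space $\mathcal H^q(X,L^k)$ of harmonic $(0,q)$-forms. He proved, on any compact complex manifold, that if $X(q-1)$ and $X(q+1)$ are empty, then the eigenvalues $\tau_i$ of $T_f$ satisfy
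\begin{equation}\label{old}
k^{-n}\sum_i a(\tau_i)\longrightarrow\int_{X(q)}a(f_\chi)\,d\mu
\end{equation}
for continuous $a$. Here $f_\chi$ is a scalar component of the symbol, recalled in part 2. In degree zero the curvature condition has since been removed, by Berman \cite{eq} for smooth metrics on big line bundles and by Finski \cite{fi1,fi2} for general Bernstein--Markov measures. The limit is then described by pluripotential theory, for which no substitute is available when $0<q<n$. In these degrees the results known to us either restrict the curvature or the spectrum, or concern low-energy forms instead of harmonic ones \cite{super,hm}. The dimensions of the two spaces can differ by a multiple of $k^n$, because the Laplacian may have many tiny positive eigenvalues; see \cite{tun}. Even for $a=1$ the left hand side of \eqref{old} was not known to converge. K\"uronya \cite{ku} defines the asymptotic cohomological functions by a $\limsup$, and Li \cite{li} records that the existence of the limit is open for projective varieties outside special cases.

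In this article the curvature condition is dropped in every degree. In part 1 we prove that
\[
v_q=\lim_{k\to\infty}k^{-n}\dim H^q(X,L^k)
\]
exists. In part 2 we find sets $\Omega_k\subset X(q)$ with $\mu(\Omega_k)=v_q$, whose perimeters are locally bounded in $X(q)$ uniformly in $k$, such that
\begin{equation}\label{new}
k^{-n}\sum_i a(\tau_i)-\int_{\Omega_k}a(f_\chi)\,d\mu\longrightarrow0
\end{equation}
for all bounded measurable symbols $f$ and all continuous $a$ (theorem \ref{main}). The sets do not depend on $f$ or $a$, and every subsequence of them has a further subsequence converging in measure. In degree zero it also follows that the contact set of the plurisubharmonic envelope has locally finite perimeter in $X(0)$. On curves this is a property of the classical obstacle problem \cite{bk}.

The proof in part 1 compares $L^k$ with $L^{kp}$ after reduction modulo a large prime $p$. The estimate used in characteristic $p$ is of the kind familiar from Hilbert--Kunz theory \cite{mo,hh}, and reduction modulo $p$ was applied to the vanishing of partial cohomology by Totaro \cite{to}. Part 2 uses the fact that holomorphic differential operators preserve both closed and exact forms. A trace identity in the spirit of \cite{bs} shows that the Bergman kernel is localized at the diagonal. We then improve this to a trace norm bound for commutators with the Kostant--Souriau operators. Bounds of a similar type are known for spectral projections of Schr\"odinger operators \cite{fm}, where they are proved by other means. The zero-one law for the Bergman function follows by rescaling to the model case of \cite{loc}.

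Two limitations should be stated. The natural final form of \eqref{new} would have a single set $\Omega$ in place of $\Omega_k$. We expect this to hold, but have not proved it for general metrics when $0<q<n$; see remark \ref{open}. Also, projectivity is used in both parts, so that for non-projective manifolds nothing is added to \cite{super}.

\part{Cohomology groups}

No metrics appear in this part. We write $h^j=\dim H^j$ and $L=A_1\otimes A_2^{-1}$, with $A_1,A_2$ very ample. A general linear projection gives a finite flat morphism $\rho:X\to\PP^n$ with $\rho^*\OO(1)=A_1$. The discriminant of the trace form on $\rho_*\OO_X$ is a non-zero section of $\OO(c)$ for some $c\geq0$. Let $\delta\in H^0(X,A_1^c)$ be its pull-back and $Y$ the divisor of $\delta$. Choose $n+1$ general members of each of $|A_1|$ and $|A_2|$. Any $r$ among these divisors and $Y$ meet in codimension $r$ or not at all.

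All these data are defined over a finitely generated subring $R\subset\C$. Put $S=\operatorname{Spec}R$ and denote the fibers over $s\in S$ by $X_s$, $Y_s$. After inverting an element of $R$ we may assume the following. The family is smooth and projective with geometrically connected fibers, $\rho$ is finite and flat, and $\delta$ is non-zero on each fiber. The above intersections are flat over $S$ and have the expected dimension in each fiber.

\begin{lem}\label{unif}
For $M=A_1^a\otimes A_2^b$ with $a,b\in\mathbb Z$, put $|M|=1+|a|+|b|$. There is a constant $C$ such that, for all $s\in S$, all $M$, all $j$ and $i=1,2$,
\[
h^j(Y_s,M)\leq C|M|^{n-1},\qquad |h^j(X_s,M\otimes A_i)-h^j(X_s,M)|\leq C|M|^{n-1}.
\]
The same bounds hold on $X$.
\end{lem}

\begin{proof}
Let $Z\subset X_s$ be the intersection of $n-d$ of the chosen divisors, possibly including $Y_s$, with $Z=X_s$ when $d=n$. It is a local complete intersection. Hence an unused member $H$ of $|A_i|$ restricts to a Cartier divisor on $Z$, and
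\[
0\to M|_Z\to (M\otimes A_i)|_Z\to (M\otimes A_i)|_{Z\cap H}\to0
\]
is exact. The numbers $h^j(Z,\OO)$ are bounded independently of $s$, by semicontinuity. Induction on $d$, starting from $d=0$ where $Z\cap H$ is empty, gives $h^j(Z,M)\leq C|M|^d$. Both bounds follow. Finally, $X$ is a base change of the generic fiber.
\end{proof}

\section{Asymptotic results for dimensions}

\begin{prop}\label{frob}
There is a constant $C$ such that, for every $k\geq1$ and every closed point $s\in S$, of residue characteristic $p$,
\[
h^q(X_s,L^{kp})\leq p^n\big(h^q(X_s,L^k)+Ck^{n-1}\big).
\]
\end{prop}

\begin{proof}
Let $F$ be the absolute Frobenius. The residue field is finite, so $F_*$ does not change the dimensions of cohomology groups. Sorting monomials by their exponents modulo $p$ shows that $F_*\OO_{\PP^n}$ is a sum of $p^n$ line bundles $\OO(-j)$ with $0\leq j\leq n$. Put $\mathcal E=\rho^*F_*\OO_{\PP^n}$.

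We claim that the natural map $\mathcal E\to F_*\OO_{X_s}$ is injective and that $\delta$ kills its cokernel (compare \cite[Lemma 6.5]{hh}). Locally $\rho$ is a free extension of regular domains $R_0\subset R_1$, with a basis $(e_i)$, and the map is $R_1\otimes_{R_0}R_0^{1/p}\to R_1^{1/p}$. The extension of fraction fields is separable, since $\delta\neq0$. Therefore $(e_i)$ is also a basis of $\operatorname{Frac}R_1^{1/p}$ over $\operatorname{Frac}R_0^{1/p}$, with the same trace form. This gives injectivity. If $y=\sum y_ie_i$ belongs to $R_1^{1/p}$, then the traces of the elements $ye_j$ lie in the normal ring $R_0^{1/p}$. By Cramer's rule $\delta y_i\in R_0^{1/p}$, as claimed.

Thus multiplication by $\delta$, from $F_*\OO_{X_s}$ to $F_*\OO_{X_s}\otimes A_1^c$, factors through $\mathcal E\otimes A_1^c$. Tensor with $L^k$ and use the projection formula. We find that the rank of
\[
\delta^p:\ H^q(X_s,L^{kp})\to H^q(X_s,L^{kp}\otimes A_1^{cp})
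\]
is at most $h^q(X_s,\mathcal E\otimes A_1^c\otimes L^k)$. By lemma \ref{unif} this is at most $p^n(h^q(X_s,L^k)+Ck^{n-1})$. On the other hand, $\delta^p$ is a composition of $p$ multiplications by $\delta$, so the dimension of its kernel is at most
\[
\sum_{i=1}^p h^{q-1}(Y_s,L^{kp}\otimes A_1^{ci})\leq Cp\,(kp)^{n-1}.
\]
Adding the two bounds proves the proposition.
\end{proof}

\begin{thm}\label{limit}
The limit $v_q=\lim_k k^{-n}h^q(X,L^k)$ exists. Moreover, there is a constant $C$ such that $h^q(X,L^k)\geq v_qk^n-Ck^{n-1}$ for all $k\geq1$.
\end{thm}

\begin{proof}
Fix $k$. By the semicontinuity theorem, $h^q(X_s,L^k)=h^q(X,L^k)$ on a non-empty open subset of $S$. This subset contains a closed point $s$ of characteristic $p$ for every large prime $p$. Semicontinuity also gives $h^q(X,L^{kp})\leq h^q(X_s,L^{kp})$. So by proposition \ref{frob},
\[
(kp)^{-n}h^q(X,L^{kp})\leq k^{-n}h^q(X,L^k)+C/k
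\]
for all large primes $p$, with $C$ independent of $k$.

Given a large integer $l$, let $p$ be the least prime with $kp\geq l$. The prime number theorem gives $kp-l=o(l)$. Then $h^q(X,L^{kp})-h^q(X,L^l)=o(l^n)$ by lemma \ref{unif}. Hence
\[
\limsup_l\, l^{-n}h^q(X,L^l)\leq k^{-n}h^q(X,L^k)+C/k .
\]
Taking the $\liminf$ over $k$ shows that the limit exists, and the same inequality is then the stated lower bound.
\end{proof}

\begin{rem}
The limit exists on any proper complex variety. Indeed, passing to a projective resolution changes $h^q(L^k)$ by $O(k^{n-1})$, by the Leray spectral sequence.
\end{rem}

\part{Harmonic forms}

Let $P^q$ be the orthogonal projection onto $\mathcal H^q(X,L^k)$ and let $K_k(x,y)$ be its kernel with respect to $\omega_n$, the \emph{Bergman kernel}. Then $K_k(x,x)$ is a non-negative endomorphism of $\Lambda^{0,q}_x$. Its trace is the \emph{Bergman function}, and we put $b_k(x)=k^{-n}\tr K_k(x,x)$. With pointwise Hilbert--Schmidt norms,
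\begin{equation}\label{rep}
k^{-n}\int_X|K_k(y,x)|^2\omega_n(y)=b_k(x),\qquad \int_Xb_k\,\omega_n=k^{-n}h^q(X,L^k).
\end{equation}

\subsection{Symbols and the model case}

At a point $x\in X(q)$ choose coordinates $z$ and a holomorphic frame of $L$ such that $\omega$ is Euclidean at $0$ and $\phi=\phi_0+O(|z|^3)$, where $\phi_0=\sum\lambda_j|z_j|^2$. Let $\chi(x)$ be the orthogonal projection of $\Lambda^{0,q}_x$ onto the line spanned by $d\bar z_1\wedge\dots\wedge d\bar z_q$. Put $\chi=0$ outside $X(q)$.

A \emph{symbol} is a bounded measurable hermitian endomorphism $f$ of $\Lambda^{0,q}$. We set
\[
T_f=P^qf|_{\mathcal H^q(X,L^k)},\qquad f_\chi=\tr(f\chi).
\]
A real form symbol in the sense of \cite{super} defines a hermitian form on each $\Lambda^{0,q}_x$, so the super Toeplitz operators of that paper are included.

We use two results from \cite{loc}; see also \cite[Theorem 5.1]{super}. The first is the local Morse inequality: the functions $b_k$ are uniformly bounded, and for every $x$ and every $\theta\in\Lambda^{0,q}_x$,
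\[
\limsup_k k^{-n}\langle K_k(x,x)\theta,\theta\rangle\leq m(x)|\chi(x)\theta|^2 .
\]
By dominated convergence it implies
\begin{equation}\label{dir}
k^{-n}\|(1-\chi)P^q\|_2^2=k^{-n}\int_X\tr\big((1-\chi)K_k(x,x)\big)\,\omega_n\longrightarrow0 ,
\end{equation}
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The second result describes the square integrable harmonic $(0,q)$-forms on $\C^n$ for the weight $e^{-\phi_0}$. They have the form
\begin{equation}\label{model}
h(\zeta)\,e^{\sum_{j\leq q}\lambda_j|z_j|^2}d\bar z_1\wedge\dots\wedge d\bar z_q,\qquad \zeta=(\bar z_1,\dots,\bar z_q,z_{q+1},\dots,z_n),
\end{equation}
with $h$ entire. The squared pointwise norm of \eqref{model} is a fixed multiple of $|h|^2e^{-\Phi}$, where $\Phi=\sum|\lambda_j||z_j|^2$.

\subsection{Small and negligible operators}

Until the end of section \ref{seccomm}, operators act on $L^k$-valued forms of all degrees $(0,*)$. Put $\D=\db+\db^*$ and $\Box=\D^2$. Let $\nabla$ be the product of the Chern connection of $L^k$ with a fixed degree preserving unitary connection on $\Lambda^{0,*}$. We need the standard bounds
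\begin{equation}\label{std}
\|\nabla u\|^2\leq C\big(\|\D u\|^2+k\|u\|^2\big),\qquad \Tr e^{-\Box/k}\leq Ck^n ,
\end{equation}
which follow from the Lichnerowicz formula and from Bismut's heat kernel asymptotics \cite[Chapter 1]{mm}. They require no curvature condition, and hold also for $L^k\otimes A$ with $A$ a fixed hermitian line bundle.

Write the Hodge decomposition as $1=P_-+P+P_+$, where $P_-$, $P$, $P_+$ project onto the image of $\db$, the kernel of $\Box$ and the image of $\db^*$. Put
\[
g(t)=\max\{0,\min\{1,2-|t|\}\},\qquad G=g(k^{-1/2}\D),\qquad \Pi_\pm=GP_\pm .
\]
Since $g$ is even, $G$ is a function of $\Box$, and $G=\Pi_-+P+\Pi_+$. By \eqref{std}, $G$ has rank $O(k^n)$. The letter $\Pi$ will stand for any one of $\Pi_-,P,\Pi_+$.

Call a sequence of operators \emph{small} if its Hilbert--Schmidt norm is $O(k^{(n-1)/2})$, and \emph{negligible} if its trace norm $\|\cdot\|_1$ is $O(k^{n-1})$. Equality modulo negligible operators is written $\equiv$. We shall use the following rules repeatedly.
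\begin{itemize}
\item The product of two small operators is negligible.
\item An operator of rank $O(k^n)$ is small if its operator norm is $O(k^{-1/2})$. It is negligible if its Hilbert--Schmidt norm is $O(k^{n/2-1})$, in particular if its operator norm is $O(k^{-1})$.
\item For a smooth vector field $V$, the operators $k^{-1}\nabla_V\Pi$ and $k^{-1}\Pi\nabla_V$ are small. Indeed, $\|\nabla\Pi\|=O(k^{1/2})$ by \eqref{std}.
\end{itemize}
In identities between differential operators, $O(k^{-j})$ denotes a bundle map of that size.

\section{Localization of the Bergman kernel}

Let $A$ be any positive power of $A_1$ and let $(\sigma_j)$ be a basis of $H^0(X,A)$. Give $A$ the metric for which $\sum|\sigma_j|^2=1$. Objects associated with $L^k\otimes A$ carry a prime. We regard $\sigma_j$ as a multiplication operator, so that $\sum\sigma_j^*\sigma_j=1$ and $\sum\sigma_j\sigma_j^*=1$.

\begin{prop}\label{inter}
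For every $\sigma\in H^0(X,A)$ the operator $\Pi'\sigma-\sigma\Pi$ is small.
\end{prop}

\begin{proof}
We have $\D'\sigma_j-\sigma_j\D=\mathbf c(\nabla\sigma_j)$, where $\mathbf c$ is the principal symbol of $\D$. The form $\sum\sigma_j^*\nabla\sigma_j$ equals $\partial\sum|\sigma_j|^2=0$. Hence the cross terms cancel when we expand the squares, and
\[
\sum_j\|\D'\sigma_ju\|^2\leq\|\D u\|^2+C\|u\|^2 .
\]
Let $u$ be a unit eigenform of $\Box$ with eigenvalue $\lambda$. The spectral measures of the forms $\sigma_ju$ for $\Box'$ add up to a probability measure with mean at most $\lambda+C$. By Jensen's inequality,
\[
\sum_j\|e^{-\Box'/2k}\sigma_ju\|^2\geq e^{-(\lambda+C)/k}.
\]
So for every orthogonal projection $E$ commuting with $\Box$,
\begin{equation}\label{jensen}
\sum_j\|e^{-\Box'/2k}\sigma_jE\|_2^2\geq e^{-C/k}\Tr(Ee^{-\Box/k}).
\end{equation}
Taking $E=1$ gives $\Tr e^{-\Box'/k}\geq e^{-C/k}\Tr e^{-\Box/k}$. The same argument applies to the $\sigma_j^*$, with the two bundles exchanged. Thus the two heat traces differ by $O(k^{n-1})$.

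Now let $E$ be $P_-$ or $P_-+P$. Since $\db$ maps the range of $P_+$ onto that of $P_-$, eigenvalue by eigenvalue,
\[
\Tr(Ee^{-\Box/k})=\frac12\Big(\Tr e^{-\Box/k}\mp\sum_jh^j(X,L^k)\Big)
\]
in the two cases. By lemma \ref{unif}, this differs from $\Tr(E'e^{-\Box'/k})$ by $O(k^{n-1})$. Multiplication by $\sigma_j$ preserves exact forms and closed forms. Hence $\sigma_jE=E'\sigma_jE$ and $E'\sigma_j-\sigma_jE=E'\sigma_j(1-E)$. Therefore
\[
\sum_j\|e^{-\Box'/2k}(E'\sigma_j-\sigma_jE)\|_2^2=\Tr(E'e^{-\Box'/k})-\sum_j\|e^{-\Box'/2k}\sigma_jE\|_2^2 ,
\]
which is $O(k^{n-1})$ by \eqref{jensen}. As $g(t)\leq e^2e^{-t^2/2}$, the operator $G'(E'\sigma-\sigma E)$ is small.

Next we show that $G'\sigma-\sigma G$ is small. Take its matrix in orthonormal eigenbases of $\D$ and $\D'$. Since $g$ is $1$-Lipschitz, each entry is at most $k^{-1/2}$ times the corresponding entry of the bounded operator $\mathbf c(\nabla\sigma)$, in absolute value. Moreover, the entry vanishes unless one of the two eigenforms lies in the range of $G$ or $G'$. The sum of the squares is thus $O(k^{-1}k^n)$.

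It follows that $G'E'\sigma-\sigma GE=G'(E'\sigma-\sigma E)+(G'\sigma-\sigma G)E$ is small for $E=P_-$, $P_-+P$ and $1$. Taking differences gives the proposition.
\end{proof}

\begin{thm}\label{local}
For every Lipschitz function $f$, the commutators $[f,\Pi]$ and $[f,\Pi']$ are small. Moreover, with $d$ the Riemannian distance,
\[
\int_{X\times X}d(x,y)^2|K_k(x,y)|^2\,\omega_n(x)\,\omega_n(y)\leq Ck^{n-1}.
\]
\end{thm}

\begin{proof}
By proposition \ref{inter} and its adjoint, $\Pi$ and $\Pi'$ have small commutators with the functions $f_{ij}=\langle\sigma_j,\sigma_i\rangle$. These functions embed $X$ in a space of matrices, since $A$ is very ample. So $d(x,y)^2\leq C\sum|f_{ij}(x)-f_{ij}(y)|^2$. The kernel of $[f,\Pi]$ is $(f(x)-f(y))\Pi(x,y)$. Hence the integral of $d(x,y)^2|\Pi(x,y)|^2$ is $O(k^{n-1})$, and likewise for $\Pi'$. This proves all the assertions.
\end{proof}

\section{Commutators and the variation of the Bergman function}\label{seccomm}

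Put $\Theta=\partial\db\phi$, so that the curvature of $\nabla$ is $k\Theta+O(1)$. For a complex valued $f\in C_c^\infty(X(q))$, define a complex vector field $V_f$ and the Kostant--Souriau operator $Q_f$ by
\[
\Theta(V_f,\cdot)=df,\qquad Q_f=f+k^{-1}\nabla_{V_f}.
\]
Since $\overline\Theta=-\Theta$, we have $Q_f^*=Q_{\bar f}+O(k^{-1})$. By theorem \ref{local}, $[Q_f,\Pi]$ is small. Our goal is to show that $[Q_f,P]$ is locally negligible.

Fix $x_0\in X(q)$. Choose rational functions $z_1,\dots,z_n$ which are coordinates centered at $x_0$. Choose a rational section $e$ of $L$ which is regular and non-zero at $x_0$, and take $\phi=-\log|e|^2$. In the frame $e^k$, consider the $2n$ operators
\begin{equation}\label{ops}
z_j,\qquad k^{-1}\partial/\partial z_j\qquad(1\leq j\leq n).
\end{equation}
In another local frame $e_0$, with $e=\psi e_0$, the second one reads $k^{-1}\partial/\partial z_j-\partial\log\psi/\partial z_j$. The poles of these operators therefore have orders bounded independently of $k$, and lie on a divisor avoiding $x_0$. We may thus choose a power $A$ of $A_1$ and $\sigma\in H^0(X,A)$, with $\sigma(x_0)\neq0$, such that $\sigma$ times each operator \eqref{ops} is a global holomorphic differential operator from $L^k$ to $L^k\otimes A$.

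Let $U\Subset X(q)$ be a coordinate ball around $x_0$, with $\sigma$ and $e$ regular and non-zero on $\overline U$. Choose $f_1,\dots,f_{2n}\in C_c^\infty(X(q))$ equal on $U$ to the functions $z_j$ and $\partial\phi/\partial z_j$. Their differentials at $x_0$ form a basis of the complexified cotangent space, because $\Theta$ is non-degenerate there. Choose also real functions $t_1,\dots,t_{2n}\in C_c^\infty(X(q))$ equal on $U$ to the real and imaginary parts of the $z_j$.

Let $r$ be less than half the radius of $U$, and let $\eta$ be a real cut-off function supported in $\{|z|<r\}$ and equal to $1$ near $x_0$. Put
\[
\Delta(f)=\eta[Q_f,P]\eta,\qquad \Delta_j=\Delta(t_j),\qquad M_k=\sum_j\|\Delta_j\|_1 .
\]
In this section the constants $C$ are independent of $r$, while those implied by $O(\cdot)$ and $\equiv$ may depend on $\eta$.

\begin{lem}\label{blocks}
We have $\eta\Pi_\pm Q_fP\eta\equiv\Pi_\pm\Delta(f)P$. If $f$ is real, then
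\[
\Delta(f)\equiv R-R^*,\qquad\text{where } R=(\Pi_++\Pi_-)\Delta(f)P .
\]
\end{lem}

\begin{proof}
Since $\Pi_\pm P=0$, we have $\Pi_\pm Q_fP=\Pi_\pm[Q_f,P]P$. The operators $[Q_f,P]$, $[\eta,\Pi_\pm]$ and $[\eta,P]$ are small, and the first assertion follows.

For any vector field $W$, the curvature term in $[\nabla_W,k^{-1}\nabla_{V_f}]$ is $\Theta(W,V_f)=-Wf$. Hence
\[
[\nabla_W,Q_f]=k^{-1}\nabla_{[W,V_f]}+O(k^{-1}).
\]
So $k[\D,Q_f]$ is a first order operator in $\nabla$ with bounded coefficients. By \eqref{std}, $\D Q_fP=[\D,Q_f]P$ has norm $O(k^{-1/2})$. As $0\leq1-g(t)\leq|t|$, the operator $(1-G)Q_fP$ has norm $O(k^{-1})$ and is negligible. Thus
\[
(1-P)Q_fP\equiv(\Pi_++\Pi_-)Q_fP.
\]
The second assertion follows from $[Q_f,P]=(1-P)Q_fP-PQ_f(1-P)$ and $Q_f^*=Q_f+O(k^{-1})$.
\end{proof}

The next lemma is a chain rule.

\begin{lem}\label{chain}
For each $f\in C_c^\infty(X(q))$ there is a constant $C$ such that
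\[
\Big\|\Delta(f)-\sum_j\frac{\partial f}{\partial t_j}(x_0)\Delta_j\Big\|_1\leq CrM_k+O(k^{n-1}).
\]
\end{lem}

\begin{proof}
Let $T$ have a kernel supported in $\{|z|<r\}^2$. For $c$ smooth on $U\times U$, let $c\circ T$ be the operator obtained by multiplying the kernel by $c(x,y)$. Cutting off $c$ and expanding it in a Fourier series gives $\|c\circ T\|_1\leq C\|T\|_1$, with $C$ depending only on $c$. If $c(x_0,x_0)=0$, write $c=\sum_l(t_l(x)c_l+t_l(y)\tilde c_l)$ with $c_l,\tilde c_l$ smooth. The bound then improves to $Cr\|T\|_1$.

Put $N_j=k^{-1}\nabla_{V_{t_j}}$, so that $Q_f=f+\sum(\partial_jf)N_j$ on $U$, where $\partial_j=\partial/\partial t_j$. In the coordinates $t$, put
\[
c_j(x,y)=\int_0^1\partial_jf(y+u(x-y))\,du .
\]
Then $\eta[f,P]\eta=\sum c_j\circ\eta[t_j,P]\eta$.

We claim that $[t_l,N_jP]=[t_l,N_j]P+N_j[t_l,P]$ is negligible. Both terms have rank $O(k^n)$, and the first has norm $O(k^{-1})$. For the second, use $\D[t_l,P]=[\D,t_l]P$, together with \eqref{std} and theorem \ref{local}:
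\[
\|N_j[t_l,P]\|_2\leq Ck^{-1}\big(\|[\D,t_l]P\|_2+k^{1/2}\|[t_l,P]\|_2\big)=O(k^{n/2-1}).
\]
This proves the claim. By taking adjoints, $[t_l,PN_j]$ is negligible as well.

Both $\partial_jf(x)-c_j(x,y)$ and $\partial_jf(y)-c_j(x,y)$ are combinations of the $t_l(x)-t_l(y)$ with smooth coefficients. Also $P(\partial_jf)N_j\equiv PN_j(\partial_jf)$. Therefore
\[
\eta(\partial_jf)N_jP\eta\equiv c_j\circ\eta N_jP\eta,\qquad \eta P(\partial_jf)N_j\eta\equiv c_j\circ\eta PN_j\eta .
\]
Altogether $\Delta(f)\equiv\sum c_j\circ\Delta_j$. Since $c_j(x_0,x_0)=\partial_jf(x_0)$, the lemma follows from the first paragraph.
\end{proof}

For the symbols $f_l$, the holomorphic structure makes half of each commutator negligible.

\begin{lem}\label{holo}
For $1\leq l\leq2n$, the operators $\Pi_+\Delta(f_l)P$ and $\Pi_-\Delta(\bar f_l)P$ are negligible.
\end{lem}

\begin{proof}
Put $f=f_l$, and let $(\Pi_>,\Pi_<)$ be either $(\Pi_+,P)$ or $(P,\Pi_-)$. By lemma \ref{blocks}, and after taking adjoints in the second case, it suffices to prove that
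\begin{equation}\label{goal}
\eta\Pi_>Q_f\Pi_<\eta\equiv0 .
\end{equation}

Let $\mathcal F$ be $\sigma$ times the operator \eqref{ops} corresponding to $f$. It acts on $(0,*)$-forms coefficientwise in holomorphic coordinates, and commutes with $\db$. So it preserves closed forms and exact forms, and the same is true of $\sigma$. Thus
\begin{equation}\label{exact}
\Pi_>'\mathcal F\Pi_<=0,\qquad \Pi_>'\sigma\Pi_<=0 .
\end{equation}

Let $V'$ and $V''$ be the $(1,0)$ and $(0,1)$ parts of $V_f$, and put $\widetilde Q=f+k^{-1}\nabla_{V'}$. On $U$ we have $V'=0$ if $f=z_j$, and $V'=\partial/\partial z_j$ if $f=\partial\phi/\partial z_j$. Moreover,
\[
k^{-1}\frac{\partial}{\partial z_j}=\frac{\partial\phi}{\partial z_j}+k^{-1}\nabla_{\partial/\partial z_j}+O(k^{-1})
\]
in the frame $e^k$. Hence, globally,
\[
\mathcal F=\sigma\widetilde Q+\mathcal R+O(k^{-1}),\qquad \mathcal R=\alpha+k^{-1}\nabla_v .
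\]
Here $\alpha$ is a smooth section of $A$ and $v$ is a smooth $A$-valued vector field. Both are independent of $k$ and vanish on $U$.

Take a smooth function $\vartheta$ equal to $1$ outside $U$ and to $0$ on the support of $\eta$. Then
\[
\eta\Pi_>'\mathcal R\Pi_<\eta=\big(\eta[\Pi_>',\vartheta]\big)\big(\alpha[\Pi_<,\eta]+k^{-1}\nabla_v\Pi_<\eta\big)
\]
is a product of two small operators. So \eqref{exact} gives $\eta\Pi_>'\sigma\widetilde Q\Pi_<\eta\equiv0$.

The operator $W=\Pi_>'\sigma-\sigma\Pi_>$ is small by proposition \ref{inter}, and $W\Pi_<=0$ by \eqref{exact}. Since $\widetilde Q\Pi_<-\Pi_<f$ is small, $W\widetilde Q\Pi_<$ is negligible. We may therefore replace $\Pi'_>\sigma$ by $\sigma\Pi_>$. Dividing by $\sigma$ on the support of $\eta$ gives $\eta\Pi_>\widetilde Q\Pi_<\eta\equiv0$.

Finally, Cartan's formula gives $\nabla_{V''}=\db\,\iota_{V''}+\iota_{V''}\db+O(1)$, while $\Pi_>\db=0$ and $\db\,\Pi_<=0$. So $k^{-1}\Pi_>\nabla_{V''}\Pi_<$ has norm $O(k^{-1})$ and is negligible. This proves \eqref{goal}.
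\end{proof}

\begin{thm}\label{bv}
If $r$ is small enough, then $\|\Delta_j\|_1=O(k^{n-1})$ for all $j$. Consequently, for every open set $E\Subset X(q)$,
\[
\sup_k\int_E|db_k|\,\omega_n<\infty .
\]
\end{thm}

\begin{proof}
Combine lemmas \ref{chain} and \ref{holo}, and invert the matrix $(\partial f_l/\partial t_j)(x_0)$ and its conjugate. This gives
\[
\|\Pi_\pm\Delta_jP\|_1\leq CrM_k+O(k^{n-1})
\]
for all $j$ and both signs. By lemma \ref{blocks}, $M_k\leq CrM_k+O(k^{n-1})$ with a new constant $C$, still independent of $r$. Each $M_k$ is finite, since $\Delta_j$ has finite rank. Fixing $r<1/(2C)$ proves the first assertion.

Let $\psi$ be a test function supported where $\eta=1$. Multiply $\Delta_j$ by $\psi$ and take the trace in degree $q$. The result is
\[
\Tr(\psi[Q_{t_j},P^q])=\Tr([\psi,Q_{t_j}]P^q)=-k^{n-1}\int_X(V_{t_j}\psi)\,b_k\,\omega_n .
\]
So the last integral is $O(\sup|\psi|)$, uniformly in $k$. The fields $V_{t_j}$ form a frame on $U$, and $b_k$ is uniformly bounded. Integration by parts therefore bounds $db_k$ in $L^1$ near $x_0$. A finite covering of $\overline E$ completes the proof.
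\end{proof}

\section{Asymptotic results for Bergman kernels and Toeplitz operators}

We first show that a limit of the functions $b_k$ takes no value strictly between $0$ and the Morse bound. The perimeter of a set $\Omega$ in an open set $E$ is the total variation of $1_\Omega$ in $E$.

\begin{prop}\label{zeroone}
Every subsequence of $(b_k)$ has a further subsequence converging in $L^1(X)$ to $1_\Omega m$, for some Borel set $\Omega\subset X(q)$ with $\mu(\Omega)=v_q$. The perimeter of $\Omega$ in any open set $E\Subset X(q)$ is bounded independently of the subsequence.
\end{prop}

\begin{proof}
The functions $b_k$ are uniformly bounded and tend to zero outside $X(q)$. By theorem \ref{bv} and Rellich's theorem, a further subsequence converges in $L^1(X)$ and almost everywhere to a function $b$. The variation of $b$ obeys the bounds of theorem \ref{bv}. Also $\int b\,\omega_n=v_q$, by \eqref{rep} and theorem \ref{limit}. Since $m$ is smooth and positive on $X(q)$, it remains to prove that $b(x)\in\{0,m(x)\}$ for almost every $x\in X(q)$.

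Put
\[
I_k(x)=k^{1-n}\int_Xd(x,y)^2|K_k(y,x)|^2\omega_n(y),\qquad
J_k(x)=k^{n-1/4}\int_{d(x,\cdot)<k^{-1/2}\log k}|db_k|\,\omega_n .
\]
By theorems \ref{local} and \ref{bv} and Fubini's theorem, $I_k+J_k$ is bounded in $L^1$ on compact subsets of $X(q)$. By Fatou's lemma, $\liminf(I_k(x)+J_k(x))$ is finite almost everywhere. Fix such a point $x$ at which $b_k(x)\to b(x)$, and pass to a subsequence along which $I_k(x)$ and $J_k(x)$ are bounded.

Use the coordinates and frame of the model case at $x$, and consider the rescaled kernels
\[
K^{(k)}(z,w)=k^{-n}K_k(z/\sqrt k,w/\sqrt k).
\]
They are locally uniformly bounded, because $b_k$ is bounded. They are annihilated by the rescaled operator $\D$ in $z$ and by its conjugate in $w$. The coefficients of these operators converge, with all derivatives on compact sets, to those for the weight $\phi_0$. By elliptic estimates, a subsequence of $K^{(k)}$ converges locally with all derivatives to a kernel $K^\infty$, harmonic in $z$ and conjugate harmonic in $w$. It is square integrable in each variable separately, by \eqref{rep} and Fatou's lemma.

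Apply \eqref{model} in both variables, with $\zeta,\zeta'$ corresponding to $z,w$. We obtain an entire function $H$ on $\C^{2n}$ such that
\[
|K^\infty(z,w)|=|H(\zeta,\bar\zeta')|\,e^{-\Phi(z)/2-\Phi(w)/2},\qquad
\lim_k b_k(z/\sqrt k)=H(\zeta,\bar\zeta)\,e^{-\Phi(z)} .
\]
On any fixed ball, the gradient of $z\mapsto b_k(z/\sqrt k)$ has $L^1$-norm $O(k^{-1/4}J_k(x))$, which tends to zero. The last limit is therefore the constant $b(x)$. An entire function is determined by its values at the points $(\zeta,\bar\zeta)$, so
\[
H(\zeta,\bar\zeta')=b(x)\exp\sum_j|\lambda_j|\zeta_j\bar\zeta_j'.
\]

The bound on $I_k(x)$ shows that the region $d(x,y)>R/\sqrt k$ contributes $O(R^{-2})$ to the first integral in \eqref{rep}. We may thus pass to the limit in that identity, and find
\[
b(x)=\int_{\C^n}|K^\infty(z,0)|^2=b(x)^2\int_{\C^n}e^{-\Phi}=b(x)^2/m(x).
\]
Hence $b(x)$ is $0$ or $m(x)$.
\end{proof}

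\begin{thm}\label{kernel}
There are Borel sets $\Omega_k\subset X(q)$ with the following properties.
\begin{enumerate}
\item $\mu(\Omega_k)=v_q$ for all $k$, and the perimeter of $\Omega_k$ in any open set $E\Subset X(q)$ is bounded uniformly in $k$.
\item $k^{-n}K_k(x,x)-1_{\Omega_k}m\chi\to0$ in $L^1(X)$.
\item For every continuous function $F$ on $X\times X$,
\[
k^{-n}\int_{X\times X}F(x,y)|K_k(x,y)|^2\omega_n(x)\,\omega_n(y)-\int_{\Omega_k}F(x,x)\,d\mu\longrightarrow0 .
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathcal C$ be the set of limit points of $(b_k)$ in $L^1(X)$. By proposition \ref{zeroone}, the distance from $b_k$ to $\mathcal C$ tends to zero. Choose an element $1_{\Omega_k}m$ of $\mathcal C$ realizing this distance up to $1/k$. Then (1) holds, and
\begin{equation}\label{bk}
\|b_k-1_{\Omega_k}m\|_{L^1}\longrightarrow0 .
\end{equation}
As $K_k(x,x)$ is non-negative, \eqref{dir} and the Cauchy--Schwarz inequality give $k^{-n}K_k(x,x)-b_k\chi\to0$ in $L^1$. This proves (2). In (3), theorem \ref{local} allows us to replace $F(x,y)$ by $F(x,x)$. The assertion then follows from \eqref{rep} and \eqref{bk}.
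\end{proof}

In degree zero the sets can be identified. Suppose that $L$ is big, and let $\phi_e$ be the upper envelope of the plurisubharmonic weights on $L$ lying below $\phi$. Berman \cite{eq} proved that $b_k$ converges in $L^1$ to $1_{\{\phi_e=\phi\}}m$. Proposition \ref{zeroone} then has the following consequence.

\begin{cor}
If $L$ is big, the contact set $\{\phi_e=\phi\}$ has locally finite perimeter in $X(0)$.
\end{cor}

We can now prove the main result.

\begin{thm}\label{main}
Let $L$ be any holomorphic line bundle with a smooth hermitian metric over the projective manifold $X$, let $0\leq q\leq n$, and let $\Omega_k$ be the sets of theorem \ref{kernel}. Let $f$ be a bounded measurable symbol, and let $\tau_i$ be the eigenvalues of $T_f$ on $\mathcal H^q(X,L^k)$. Then, for every continuous function $a$ on the real line,
\[
\lim_{k\to\infty}\Big(k^{-n}\sum_ia(\tau_i)-\int_{\Omega_k}a(f_\chi)\,d\mu\Big)=0 .
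\]
Every subsequence has a further subsequence along which, simultaneously for all $f$,
\[
k^{-n}\sum_i\delta_{\tau_i}\longrightarrow(f_\chi)_*(1_\Omega\,\mu)
\]
weakly. Here $\Omega$ is a set of locally finite perimeter in $X(q)$ with $\mu(\Omega)=v_q$.
\end{thm}

\begin{proof}
Write $T\sim T'$ if $\|T-T'\|_2=o(k^{n/2})$. Let $u$ be a bounded measurable function and $u'$ a Lipschitz function. Since $b_k$ is bounded, theorem \ref{local} gives
\[
\|[u,P^q]\|_2\leq Ck^{n/2}\|u-u'\|_{L^2}+O(k^{(n-1)/2}).
\]
By density, $[u,P^q]\sim0$. Next, $\chi P^q\sim P^q$ by \eqref{dir}, and $\chi f\chi=f_\chi\chi$. Hence $P^qfP^q\sim P^qf_\chi P^q$, and so
\[
(P^qfP^q)^l\sim P^qf_\chi^lP^q\qquad(l\geq1).
\]
These operators have rank $O(k^n)$, so their traces differ by $o(k^n)$. Together with \eqref{bk} this yields
\[
k^{-n}\Tr T_f^l=\int_Xf_\chi^l\,b_k\,\omega_n+o(1)=\int_{\Omega_k}f_\chi^l\,d\mu+o(1).
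\]
The same formula holds for $l=0$, by theorem \ref{limit}. All eigenvalues lie in a fixed interval, so the first assertion follows from the Weierstrass theorem. The second follows from proposition \ref{zeroone} and \eqref{bk}.
\end{proof}

If $X(q-1)$ and $X(q+1)$ are empty, Demailly's strong Morse inequalities give $v_q=\mu(X)$. Then $\Omega_k=X(q)$ up to a null set, and we recover \eqref{old}. In general $\Omega_k$ is a proper subset. For example, let $X=\PP^1\times\PP^1$, $L=\OO(1,-1)$ and $q=1$. Then $v_1=1$, and integrating $c_1(L)^2$ shows that $\mu(X)>1$ whenever the metric has $X(0)$ or $X(2)$ non-empty. For such a metric the harmonic forms fill a part of $X(1)$ of positive measure and avoid another such part.

\begin{rem}\label{open}
We conjecture that the set $\Omega$ in theorem \ref{main} does not depend on the subsequence. This holds in degree zero by \cite{eq}, and in any degree when $v_q$ equals $0$ or $\mu(X)$. By \eqref{bk} it is equivalent to the weak convergence of the measures $b_k\omega_n$. The argument of part 1 proves the convergence of their total mass. It does not locate the mass, because the hermitian metric has no reduction modulo $p$.
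\end{rem}

\begin{thebibliography}{99}

\bibitem{bs} Berger, C. A.; Shaw, B. I.: Selfcommutators of multicyclic hyponormal operators are always trace class. Bull. Amer. Math. Soc. 79 (1973).

\bibitem{loc} Berman, R.: Bergman kernels and local holomorphic Morse inequalities. Math. Z. 248 (2004), 325--344.

\bibitem{super} Berman, R.: Super Toeplitz operators on line bundles. arXiv:math/0406032.

\bibitem{eq} Berman, R.: Bergman kernels and equilibrium measures for line bundles over projective manifolds. Amer. J. Math. 131 (2009), 1485--1524.

\bibitem{tun} Berman, R.: Tunneling, the Quillen metric and analytic torsion for high powers of a holomorphic line bundle. arXiv:1106.2965.

\bibitem{bg} Boutet de Monvel, L.; Guillemin, V.: The spectral theory of Toeplitz operators. Ann. of Math. Studies 99, Princeton University Press, 1981.

\bibitem{bk} Brezis, H.; Kinderlehrer, D.: The smoothness of solutions to nonlinear variational inequalities. Indiana Univ. Math. J. 23 (1974), 831--844.

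\bibitem{de} Demailly, J.-P.: Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie. Ann. Inst. Fourier 35 (1985), 189--229.

\bibitem{fi1} Finski, S.: Bernstein--Markov measures and Toeplitz theory. arXiv:2506.01610.

\bibitem{fi2} Finski, S.: On the localization of the Bergman kernel and applications to Toeplitz theory. arXiv:2508.03416.

\bibitem{fm} Fournais, S.; Mikkelsen, S.: An optimal semiclassical bound on certain commutators. arXiv:1912.08467.

\bibitem{hh} Hochster, M.; Huneke, C.: Tight closure, invariant theory, and the Brian\c con--Skoda theorem. J. Amer. Math. Soc. 3 (1990), 31--116.

\bibitem{hm} Hsiao, C.-Y.; Marinescu, G.: Berezin--Toeplitz quantization for lower energy forms. Comm. Partial Differential Equations 42 (2017), 895--942.

\bibitem{ku} K\"uronya, A.: Asymptotic cohomological functions on projective varieties. Amer. J. Math. 128 (2006), 1475--1519.

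\bibitem{li} Li, W.: Asymptotic cohomological functions and volumes on proper schemes. arXiv:2607.09021.

\bibitem{mm} Ma, X.; Marinescu, G.: Holomorphic Morse inequalities and Bergman kernels. Progress in Math. 254, Birkh\"auser, 2007.

\bibitem{mo} Monsky, P.: The Hilbert--Kunz function. Math. Ann. 263 (1983), 43--49.

\bibitem{to} Totaro, B.: Line bundles with partially vanishing cohomology. J. Eur. Math. Soc. 15 (2013), 731--754.

\end{thebibliography}
\end{document}
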